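# Small-time simultaneous global exact controllability of 1D bilinear Schrödinger equations with one control

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ linear Schrödinger equations on an interval, driven by the same scalar bilinear control. We prove global exact controllability in every time $T>0$, in the optimal space $H^3_{(0)}$, for every $N$ and an arbitrary potential. Among dipole moments whose derivative is nonzero almost everywhere, we determine exactly those for which this property holds. They include $\mu(x)=x$ and an open dense set. The proof combines a transfer of the state to high frequencies, resonant pulses analysed with the divisor bound, and a Fredholm property of the linearized system.

## 1 Introduction

Consider $N$ identical non-interacting particles in the interval $(0,1)$, placed in a potential $V$ and coupled to a field of real amplitude $u(t)$ through a dipole moment $\mu$. Their wave functions solve

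$$
\begin{cases}
i\partial_t\psi^j=(-\partial_{xx}^2+V(x))\psi^j-u(t)\mu(x)\psi^j, & (t,x)\in(0,T)\times(0,1),\\
\psi^j(t,0)=\psi^j(t,1)=0, & j\in\{1,\dots,N\},\\
\psi^j(0,x)=\psi_0^j(x).
\end{cases}\tag{1.1}
$$

The state is $\psi=(\psi^1,\dots,\psi^N)$ and the control is $u$. Let $\mathcal S$ be the unit sphere of $L^2((0,1),\mathbb C)$, and set

$$H^3_{(0)}=\{f\in H^3((0,1),\mathbb C)\,;\ f=f''=0\text{ at }0\text{ and }1\}.$$

Two $N$-tuples are *unitarily equivalent* if one unitary operator of $L^2$ maps the first to the second.

**Main Theorem.** *Let $V,\mu\in H^3((0,1),\mathbb R)$, and assume that*

$\mathrm{(C_1)}$ *$\mu'(x)\neq0$ for almost every $x$.*

*Then the following statements are equivalent.*

**(a)** *The function $\mu$ satisfies both of the conditions*

$\mathrm{(C_2)}$ *$(\mu'(0),\mu'(1))\ne(0,0)$,*

$\mathrm{(C_3)}$ *$\mu(1-x)\neq\mu(x)$ for some $x$.*

**(b)** *For every $N\ge1$, every $T>0$ and all unitarily equivalent $\psi_0,\psi_f\in(\mathcal S\cap H^3_{(0)})^N$, there is $u\in L^2((0,T),\mathbb R)$ for which the solution of (1.1) satisfies $\psi(T)=\psi_f$.*

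**(c)** *Statement (b) holds for $N=1$.*

The evolution is unitary and preserves $H^3_{(0)}$, so (b) identifies the reachable set at every time. Conditions $\mathrm{(C_1)}$–$\mathrm{(C_3)}$ do not involve $V$. They hold for $\mu(x)=x$. More generally, they hold when the critical points of $\mu$ are nondegenerate and $\mu'(0)+\mu'(1)\ne0$, which defines an open dense subset of $H^3$ and of $H^4$. Every nonconstant analytic function satisfies $\mathrm{(C_1)}$. Some assumption of this kind is needed (Remark 5.1).

The result we improve is due to Morancey and Nersesyan [20]. For $V\in H^4$ and $\mu$ in a residual set depending on $V$, they proved simultaneous global exact controllability for $H^4$ states, in a large time depending on the states. They left open the optimal space $H^3_{(0)}$ and the reduction of the control time. The Main Theorem settles both questions.

Exact controllability of (1.1) fails in $H^2\cap H^1_0$, by a theorem of Ball, Marsden and Slemrod [1]. Local exact controllability in smoother spaces was obtained by Beauchard [2] and Beauchard and Laurent [4], and for two or three particles by Morancey [19]. Global results in large time rely on Galerkin approximations [13] or Lyapunov functions [21]. Duca [15] treated infinitely many particles in projection. With small controls there are obstructions to controllability in small time [5, 14, 19], and Bournissou [9] overcame one of them with a cubic term. These obstructions do not apply here, because our controls are large.

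The global small-time results known to us concern other models. Boussaïd, Caponigro and Chambrion [10] treated the drift $|\Delta|^\alpha$, $\alpha>5/2$, on the circle. Following the phase control of Duca and Nersesyan [16], Beauchard and Pozzoli [6, 7] proved $L^2$-approximate controllability on $\mathbb R^d$ and $\mathbb T^d$ with several controls. For a dipolar control on $\mathbb R^d$ there can be a positive minimal time [3]. The closest exact results are those of Nersesyan [22] and of Buffe, Duca and Robert [11]. They treat one equation, possibly nonlinear, on the circle, with five controls, two of which have nonsmooth profiles. For (1.1), we know of no earlier proof even of small-time global $L^2$-approximate controllability with $N=1$.

Several tools are borrowed.

- The conjugation by a primitive of the control is used in [5], and phase multiplication by short strong controls in [16].
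- Resonant excitation is classical (see [12]), and high energy levels are used to save time in [10].
- The Talbot formula is used in bilinear control in [22].
- The norms of Section 3.7 are of the type introduced by Bourgain [8]. They are combined with divisor bounds for bilinear potentials in [11].
- Time reversal is used as in [20].

**Structure of the article.** Section 2 collects preliminary facts. Section 3 proves small-time approximate controllability in $H^3_{(0)}$: the state is sent to frequencies near a large number $K$, where it can be rotated quickly, and the error is then reduced to a high negative power of $K$. Section 4 shows that every reachable set has nonempty interior. Section 5 deduces the Main Theorem. Two computations are postponed to the Appendix.

### Notations

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product (linear in the first variable) and the norm of $L^2$. The symbol $\|\cdot\|$ also denotes the norm of $(L^2)^N$ and the operator norm. Operators act on tuples componentwise. An *$N$-frame* is an orthonormal $N$-tuple.

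Let $A=-\partial_{xx}^2+V$, with domain $H^2\cap H^1_0$, eigenvalues $\lambda_1<\lambda_2<\cdots$ and real normalized eigenfunctions $\varphi_k$. Adding a constant to $V$ multiplies $\psi(T)$ by a fixed phase, so we assume $V\ge1$. We have $H^3_{(0)}=\mathcal D(A^{3/2})$.

We set $f_k=\langle f,\varphi_k\rangle$ and $|f|_\infty=\sup_k|f_k|$, and $M_{pq}=\langle M\varphi_q,\varphi_p\rangle$ for an operator $M$. The *modes* of $f$ are the indices $k$ with $f_k\ne0$. The projection onto the modes in a set $I$ is $P_I$. Finally,

$$(y\wedge z)f=\langle f,z\rangle y-\langle f,y\rangle z,\qquad \hat a(\omega)=\int_{\mathbb R}a(t)e^{i\omega t}\,dt .$$

The operator $y\wedge z$ is skew-adjoint. If $y,z$ are orthonormal, $e^{t\,y\wedge z}$ rotates $z$ towards $y$ by the angle $t$.

## 2 Well-posedness and spectral estimates

The next statement is [4, Propositions 2 and 3]; see [20, Proposition 2.1] for $V\ne0$.

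**Proposition 2.1.** *For $u\in L^2((0,T),\mathbb R)$, the propagator $U_t$ of (1.1) is unitary in $L^2$ and bounded in $H^3_{(0)}$. For $\psi\in H^3_{(0)}$, the map $u\mapsto U_T\psi\in H^3_{(0)}$ is $C^1$, with differential*

$$v\mapsto iU_T\int_0^Tv(t)\,U_t^{-1}\mu U_t\psi\,dt .$$

*For fixed $u$, the norm of this differential is at most $C\|\psi\|_{H^3}$.*

The *time-reversed* control $u(T-\cdot)$ has propagator $f\mapsto\overline{U_T^{-1}\bar f}$. In particular, $U_T$ is an isomorphism of $H^3_{(0)}$. If $u\in C_0^\infty(0,T)$ and $f\in\bigcap_n\mathcal D(A^n)$, differentiation in time shows that $t\mapsto U_tf$ is smooth with values in $\mathcal D(A)$.

If $\dot a=u$, then $\phi=e^{-ia\mu}\psi$ solves

$$i\partial_t\phi=(A+aD+a^2Q)\phi,\qquad D=i[A,\mu]=-i(2\mu'\partial_x+\mu''),\qquad Q=(\mu')^2.\tag{2.1}$$

By [23, Chapter 2, Theorem 4], uniformly in $x$,

$$\lambda_k=\pi^2k^2+\int_0^1V+o(1),\quad \varphi_k=\sqrt2\sin k\pi x+O(1/k),\quad \varphi_k'=\sqrt2k\pi\cos k\pi x+O(1).\tag{2.2}$$

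A nonzero integer $n$ has $O_\epsilon(|n|^\epsilon)$ representations as a sum or difference of two squares [17, Theorems 315 and 338]. Hence, uniformly in $x\in\mathbb R$ and $R\ge1$,

$$\#\{k,p\le M\,;\ |\lambda_k\pm\lambda_p-x|\le R\}\le C_\epsilon M^\epsilon R,\tag{2.3}$$

where the pairs $k=p$ are excluded for the minus sign.

We also use Beurling's theorem [18, Theorem 9.2]. If a real sequence $(\omega_n)$ is uniformly separated and has upper density zero, then $(e^{i\omega_nt})$ is a Riesz sequence in $L^2(0,T)$ for every $T>0$.

Note that $D_{pq}=i(\lambda_p-\lambda_q)\mu_{pq}$. The next lemma is proved in Section 6.1.

**Lemma 2.2.**

(i) *For $p\ne q$,*

$$(\lambda_p-\lambda_q)^2\mu_{pq}=4\pi^2pq\Big((-1)^{p+q}\mu'(1)-\mu'(0)+O\big(|p-q|^{-1}+p^{-1}+q^{-1}\big)\Big).$$

*In particular, $|D_{pq}|\le Cpq/|\lambda_p-\lambda_q|\le C\min(p,q)/|p-q|$.*

(ii) *$|Q_{pq}|\le C/|p-q|$ for $p\neq q$, and $Q_{pp}=\int_0^1Q+O(1/p)$.*

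(iii) *For fixed $q$, $k^3\mu_{kq}$ has a limit $b_q^+$ along even $k$ and a limit $b_q^-$ along odd $k$, with $|b_q^\pm|\le Cq$. Under $\mathrm{(C_2)}$, for each sign, infinitely many $b_q^\pm$ are nonzero.*

## 3 Approximate controllability in small time

### 3.1 Statement and conventions

Conditions $\mathrm{(C_1)}$–$\mathrm{(C_3)}$ are assumed throughout Sections 3 and 4.

**Theorem 3.1.** *Let $T>0$, and let $\psi_0,\psi_f$ be $N$-frames with finitely many modes. There is a sequence of controls in $C_0^\infty((0,T),\mathbb R)$ along which $U_T\psi_0\to\psi_f$ in $H^3$.*

By starting with a free evolution, we may assume $T\le1$.

In this section, vectors and controls are families indexed by an integer $K\to\infty$, and inequalities are meant for large $K$. Constants do not depend on $K$, and $O(K^{-\infty})$ means $O(K^{-n})$ for every $n$. An estimate proved for arbitrary families is uniform in any auxiliary parameter, since one can choose its worst value for each $K$. The letter $L$ denotes a quantity with $K\le L=K^{1+o(1)}$, which may be enlarged when needed.

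A bounded family $f$ is *localized* if $\|P_{>K^{1+\epsilon}}f\|=O(K^{-\infty})$ for every $\epsilon>0$. By a diagonal argument, this is equivalent to $\|P_{>L}f\|=O(K^{-\infty})$ for some $L$.

A control is *tame* if it belongs to $C_0^\infty$, its $C^2$ norm is at most $K^9$, and both its propagator and the inverse map localized families to localized families. The zero control is tame. Tameness is preserved by time reversal and by a fixed number of concatenations.

Controls will be put together from a fixed number of pieces. We often write $T$ for the duration of each piece. None of the exponents below depends on $T$.

### 3.2 Kicks

The following lemma is proved in Section 6.2.

**Lemma 3.2.** *Let $K^{-2}\le\sigma\le1$ and $s^2\sigma\le1$. There is a tame control on $[0,\sigma]$, called a kick of strength $s$, whose propagator $W$ satisfies*

$$\|W^{\pm1}f-e^{\pm is\mu}f\|\le C\sigma(\|Af\|+s^2\|f\|),\tag{3.1}$$

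$$\|(1+\sigma A)^nW^{\pm1}(1+\sigma A)^{-n}\|\le C_n\qquad(n\in\mathbb N).\tag{3.2}$$

A strong kick converts position into energy. More precisely, if $|s|\to\infty$, $\|f\|\le1$ and $\|Af\|=o(s^2)$, then

$$\Phi(A/s^2)e^{is\mu}f=\Phi(Q)e^{is\mu}f+o(1)\tag{3.3}$$

for every continuous $\Phi$ on $[0,\infty)$ vanishing at infinity. Indeed, $g=(1+Q)^{-1}f$ satisfies the same assumptions as $f$, and (2.1) gives $(1+A/s^2)e^{is\mu}g=e^{is\mu}f+o(1)$. This proves (3.3) for $\Phi(x)=(1+x)^{-1}$ and its powers. The Stone–Weierstrass theorem gives the general case.

One kick does not raise the energy of a state concentrated near a critical point of $\mu$. Two kicks raise the energy of a fixed fraction of any low-frequency state.

**Lemma 3.3.** *Let $0<\delta<1/10$ and $P=P_{\le K^{1-\delta}}$. There are $c>0$ and a tame control on $[0,T]$ whose propagator $S$ satisfies $\|PSP\|\le1-c$. Moreover, for fixed $a<b$ with $b>1-\delta/2$,*

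$$\|P_{\ge K^b}S^{\pm1}P_{\le K^a}\|+\|P_{\le K^a}S^{\pm1}P_{\ge K^b}\|=O(K^{-\infty}).\tag{3.4}$$

These properties are unchanged if $S$ is composed with a free evolution.

*Proof.* *First step: an uncertainty principle.* By $\mathrm{(C_1)}$, we can fix $\epsilon>0$ and an odd prime $m$ such that $\tau:=2/(\pi m)<T$ and the set $\{|\mu'|\le\epsilon+\|\mu''\|_\infty/m\}$ has measure less than $1/2$.

Extend functions oddly, and sets symmetrically, to $\mathbb R/2\mathbb Z$. Every coset of $\frac2m\mathbb Z$ then has fewer than $m/2$ points in $E_0=\{|\mu'|\le\epsilon\}$, as one sees by measuring the $1/m$-neighbourhoods of these points.

Let $A_0=-\partial_{xx}^2$. Expanding $k\mapsto e^{-2\pi ik^2/m}$ in characters of $\mathbb Z/m\mathbb Z$ gives the Talbot formula

$$e^{-i\tau A_0}v(x)=g_0\sum_{j=0}^{m-1}e^{2\pi i\,4^{-1}j^2/m}\,v(x+2j/m),\qquad|g_0|=m^{-1/2},$$

where $4^{-1}$ is taken modulo $m$. On each coset this is the discrete Fourier matrix, up to a permutation and diagonal unitary factors. By Chebotarev's theorem, all square submatrices of the Fourier matrix of prime order are invertible (see [24]). Consequently, if $E,E'$ are disjoint or are both contained in $E_0$, then

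$$\|e^{-i\tau A_0}v\|_{L^2((0,1)\setminus E')}\ge c_m\|v\|\quad\text{for all $v$ vanishing outside }E,\tag{3.5}$$

with $c_m>0$. Indeed, in both cases $\#E+\#E'\le m$ on every coset.

*Second step: construction.* Take $\sigma=K^{-2+\delta}$ and $s=K^{1-3\delta/4}$. Apply a kick of strength $2s$, the zero control for time $\tau$, and a kick of strength $s$. Call the propagator $S$; the remaining time is filled with the zero control. Estimate (3.4) follows from (3.2) and its adjoint.

Suppose that $\|PSP\|\to1$ along a subsequence. Then $Sf-g\to0$ for some unit vectors $f,g$ in the range of $P$. By (3.1), the vectors $\tilde f=e^{2is\mu}f$ and $\tilde g=e^{-is\mu}g$ satisfy $e^{-i\tau A}\tilde f=\tilde g+o(1)$. Applying $\Phi(A/s^2)$ and (3.3), we get

$$e^{-i\tau A}\Phi(4Q)\tilde f=\Phi(Q)\tilde g+o(1).\tag{3.6}$$

If $\Phi(0)=1$, (3.3) also gives $\langle\tilde f,\varphi_k\rangle=\langle\tilde f,\Phi(4Q)\varphi_k\rangle+o(1)$ for fixed $k$. By $\mathrm{(C_1)}$, $\|\Phi(4Q)\varphi_k\|$ can be made arbitrarily small, so $\tilde f\rightharpoonup0$. By (2.2), $e^{-i\tau A}-e^{-i\tau(A_0+\int V)}$ is compact. We may therefore replace $A$ by $A_0+\int V$ in (3.6).

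Take a finite continuous partition of unity on $[0,4\|Q\|_\infty]$ whose elements $\Phi$ are supported in $[0,\epsilon^2]$ or in intervals $[r,2r]$ with $r>0$. The sets $E=\{\Phi(4Q)\ne0\}$ and $E'=\{\Phi(Q)\neq0\}$ both lie in $E_0$ in the first case, and are disjoint in the second. Thus (3.5) and (3.6) give $\Phi(4Q)\tilde f\to0$. Summing over $\Phi$ contradicts $\|\tilde f\|=1$. ∎

### 3.3 Pulses and rotations

By $\mathrm{(C_2)}$, we can fix $\epsilon_0\in\{0,1\}$ with $(-1)^{\epsilon_0}\mu'(1)\ne\mu'(0)$. Let $0<\delta<1/10$. Two indices $k,l\in[K^{1-\delta},L]$ are *coupled* if

$$|k-l|\ge K^{1-\delta}\quad\text{and}\quad k+l\equiv\epsilon_0\pmod 2.$$

A *star* is an operator $y\wedge\varphi_l$ such that all modes of $y$ are coupled to $l$. Its *moduli* are the numbers $|y_k|$. Conjugation by $e^{itA}$ maps a star to a star with the same moduli.

The following proposition is the main estimate of the article. We first derive Theorem 3.1 from it, and prove it in Section 3.7.

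**Proposition 3.4.** *There is an absolute constant $\kappa\ge1$ with the following property. Let $K^{-1/2}\le\tau\le1$, and let $X=\sum_iy^i\wedge\varphi_{l_i}$ be a finite sum of stars such that*

$$\sum_i\|y^i\|\le\eta,\qquad\sum_i|y^i|_\infty\le\eta'\le\tau\eta,\qquad\eta^2\le K^{-\kappa\delta}\tau.$$

*There is a tame control on $[0,\tau]$, called the pulse generated by $X$, which is real-linear in $X$ and independent of $L$. Its propagator $U$ has the following properties.*

(i) *For every $n$ there is $C_n\geq 1$, independent of $L$, such that $\|P_{>C_nL}UP_{\le L}\|\le K^{-n}$.*

(ii) *$\|(e^{i\tau A}U-I-X)P_{\le L}\|\le K^{\kappa\delta}\tau^{-1}(\eta'+\eta^2)+O(K^{-\infty})$.*

(iii) *If $X$ is a single star $y\wedge\varphi_l$, there is $\beta\in[0,K^{\kappa\delta}\eta^2/\tau]$, a fixed linear combination of the $|y_k|^2$, such that*

$$\|(e^{i\tau A}U-(1-i\beta)I-X)P_{[K^{1-\delta},L]}\|\le K^{\kappa\delta}\big(\tau^{-1}\eta'+\tau^{-7/8}\eta^2+\tau^{-3/2}\eta^3\big)+O(K^{-\infty}).$$

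*The time reversal of a pulse is a pulse generated by stars with the same moduli.*

Because $7/8<1$, many short pulses can be added up to a rotation of order one. Fix

$$\theta_0=10^{-4},\qquad\delta_0=\theta_0/(400\kappa),\qquad c_0=\delta_0/4 .$$

**Lemma 3.5.** *Let $\delta=\delta_0$, $\theta\in\{\theta_0,1/3\}$ and $T'=TK^{-\theta/100}$. Let $X_i=y^i\wedge\varphi_{l_i}$, $1\le i\le m$, be stars with $\|y^i\|\le C$ and $|y^i|_\infty\le CK^{-\theta}$. Let $[t_i,t_i+T']$ be successive nonoverlapping subintervals of $[0,T]$. Then there are a tame control on $[0,T]$ and $\beta\in\mathbb R$ such that*

$$\|(U_T-e^{-i\beta}e^{-iTA}e^{X_m}\cdots e^{X_1})P_{[K^{1-\delta},L]}\|\le K^{-\theta/40}.\tag{3.7}$$

*The control and $\beta$ are sums of $m$ terms. The $i$-th term is continuous in $(y^i,t_i)$ and vanishes when $y^i=0$. The number $\beta$ depends on the $y^i$ only through their moduli.*

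*Proof.* Divide each subinterval into $\nu=\lceil K^{\theta/2}\rceil$ parts of length $\tau=T'/\nu$. On a part $[t,t+\tau]$ of the $i$-th subinterval, use the pulse generated by $e^{-itA}X_ie^{itA}/\nu$. Use the zero control elsewhere.

Proposition 3.4 applies with $\eta=C/\nu$ and $\eta'=CK^{-\theta}/\nu$. On the modes in $[K^{1-\delta},L]$, the propagator $U$ of this pulse satisfies

$$\|e^{i(t+\tau)A}Ue^{-itA}-e^{-i\beta_i}e^{X_i/\nu}\|\le\epsilon:=CK^{2\kappa\delta}(T')^{-2}\nu^{-9/8}.$$

The unitary operators $e^{X_i/\nu}$ preserve the span of these modes, so the errors add. Since $m\le K^{\theta/100}$,

$$m\nu\epsilon\le CK^{2\kappa\delta+3\theta/100-\theta/16}\le K^{-\theta/40}.$$

This proves (3.7).

Tameness needs an argument, because the number of pulses grows with $K$. Let $f=P_{\le L}f$ be a unit vector. Fix $n$ and set $L_j=C_n^jL$. Let $x_j(r)$ be the norm of the projection $P_{>L_j}$ of the state after $r$ pulses.

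Before the $r$-th pulse, split the state at $L_{j-1}$ and $L_j$. Use (i) on the lowest part and unitarity on the highest. On the middle part the star vanishes, so the pulse is diagonal up to an error $\epsilon$. Hence

$$x_j(r)\le x_j(r-1)+\epsilon\,x_{j-1}(r-1)+K^{-n}.$$

As $m\nu\le K$, this gives $\max_rx_j\le K^{-\theta/40}\max_rx_{j-1}+K^{1-n}$. Therefore $\max_rx_n\le K^{-n\theta/40}+nK^{1-n}$. Since $n$ is arbitrary, $U_T$ preserves localization. The same argument for the time-reversed control treats $U_T^{-1}$. ∎

By conjugating the stars with free evolutions, we may concatenate a fixed number of these controls, with either value of $\theta$. Estimate (3.7) then holds with error $CK^{-\theta_0/40}$.

### 3.4 Controllability at high frequencies

**Proposition 3.6.** *Let $M$ be fixed, and let $f,g$ be $M$-frames with modes in $[K^{1-\delta_0},L]$. There is a tame control on $[0,T]$ such that $\|U_Tf-g\|\le K^{-c_0}$.*

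*Proof.* *First step: frames of pure parity.* Suppose that, for each $j$, all modes of $f^j$ and $g^j$ have the same parity.

We begin by spreading out the large coefficients of $f$. At most $MK^{2\theta_0}$ indices $k$ satisfy $\max_j|f_k^j|>K^{-\theta_0}$. To each of them attach $n=\lceil K^{2\theta_0}\rceil$ indices $k'\in[2L,3L]$ of the same parity as $k$, using disjoint sets for different $k$.

Let $e$ be the normalized sum of the $\varphi_p$ with $p\in[4L,5L]$ and $p+k\equiv\epsilon_0$. Rotate $\varphi_k$ to $e$. Then use $n$ rotations in the planes $(e,\varphi_{k'})$ to send $e$ to $n^{-1/2}\sum\varphi_{k'}$. Doing this for each $k$ takes $O(K^{4\theta_0})\le K^{1/300}$ rotations, all allowed in Lemma 3.5 with $\theta=1/3$. The resulting frame $\tilde f$ has the same parities as $f$, and $|\tilde f^j|_\infty\le K^{-\theta_0}$.

Define $\tilde g$ in the same way. Choose distinct $l_j\in[6L,7L]$ coupled to the modes of $\tilde f^j$ and $\tilde g^j$. Rotate every $\tilde f^j$ to $\varphi_{l_j}$, and then every $\varphi_{l_j}$ to $\tilde g^j$. These $2M$ rotations are allowed with $\theta=\theta_0$. Finally, undo the spreading of $g$.

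Lemma 3.5 gives $U_Tf=e^{-i\beta}e^{-iTA}g+O(K^{-\theta_0/40})$. Replacing $g$ by $e^{i\beta}e^{iTA}g$ changes no modulus, so it does not change $\beta$. We thus reach $g$ with error $O(K^{-\theta_0/40})$.

*Second step: changing the parity.* Write $\check v(x)=v(1-x)$. By (2.2), $\check\varphi_k=(-1)^{k+1}\varphi_k+O(1/k)$. Hence, on modes at least $K^{1-\delta_0}$, reflection differs from the diagonal operator $(-1)^{k+1}$ by $O(K^{-1/3})$ in Hilbert–Schmidt norm.

Let $\ell=K^{1-\delta_0/2}$. It follows that a function $v$ with $\|A^{\pm1/2}v\|\le C\ell^{\pm1}$ and $\check v=v$ lies within $O(K^{-\delta_0/2})$ of a vector with only odd modes, all in $[K^{1-\delta_0},K]$. If $\check v=-v$, the same holds with even modes.

By $\mathrm{(C_3)}$, there are $x_0\in(0,1/2)$ and $s\in\mathbb R$ with $s(\mu(x_0)-\mu(1-x_0))=\pi$. Take $\zeta\in C_0^\infty(0,1)$ with $\|\zeta\|^2=1/2$ and $\int\zeta=0$. For $1\le j\le M$, set

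$$v^j=\ell^{1/2}\zeta(\ell(x-\tfrac12)-j),\qquad w^j=\ell^{1/2}\zeta(\ell(x-x_0)-j).$$

These functions satisfy the above bounds. Up to $O(1/\ell)$, multiplication by $e^{is\mu}$ maps

$$v^j+\check v^j\mapsto e^{is\mu(1/2)}(v^j+\check v^j),\qquad w^j-\check w^j\mapsto e^{is\mu(x_0)}(w^j+\check w^j).$$

Now let $f$ be arbitrary. Choose a $2M$-frame with modes in $[K^{1-\delta_0},L]$ whose span contains $f$, made of $M$ vectors with odd modes and $M$ vectors with even modes. By the first step and orthonormalization, we can steer it to within $O(K^{-\delta_0/2})$ of $(v^j+\check v^j,\,w^j-\check w^j)_j$.

Next apply a kick of strength $s$ and duration $K^{-2}$. By (3.1), the image of $f$ is now within $O(K^{-\delta_0/2})$ of a frame with only odd modes in $[K^{1-\delta_0},K]$. Do the same for $\bar g$, reverse time, and join the two frames by the first step. ∎

### 3.5 Removal of the low frequencies

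Given $\delta\le\delta_0$, put $K_1=K^{1-\delta/4}$. For each of the intervals $[K_1,2K_1]$ and $[4K_1,5K_1]$, and for each parity, choose two $N$-frames with modes of that parity in that interval. One consists of eigenfunctions. The other consists of *flat* vectors $z$, meaning that $|z|_\infty\le CK_1^{-1/2}$. We take these $8N$ vectors with disjoint sets of modes, and denote their set by $\mathcal Z$ and their span by $Z$.

An $N$-frame $h$ is a *hub* if, for each of the eight frames $(z^j)$, the matrix $(\langle h^i,z^j\rangle)$ has an inverse bounded independently of $K$. For example, $8^{-1/2}$ times the sum of the eight frames is a hub. Stars move a hub in every high-frequency direction, modulo $Z$.

**Lemma 3.7.** *Let $h$ be a hub, $0<\theta\le\theta_0$ and $\rho>0$. Let $y$ be an $N$-tuple with modes in $[K^{1-\delta},L]$ and $\|y\|\le\rho$. There are vectors $v^z$, $z\in\mathcal Z$, depending continuously on $y$, such that*

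$$X=\sum_{z\in\mathcal Z}v^z\wedge z\quad\text{satisfies}\quad Xh-y\in Z^N.$$

*Moreover:*

- *$\|v^z\|\le C\rho$, and the modes of $v^z$ are coupled to those of $z$;*
- *if $z$ is an eigenfunction, then $|v^z|_\infty\le CK^{-\theta}\rho$;*
- *if $z$ is flat, every mode $k$ of $v^z$ satisfies $\max_j|y_k^j|>K^{-\theta}\rho$, so there are at most $K^{2\theta}$ of them.*

*Proof.* Split $y$ into four parts, according to the parity of $k$ and whether $k\le3K_1$. Split each coefficient further into its nearest point in the disc of radius $K^{-\theta}\rho$ and a remainder. This gives eight pieces, continuous in $y$.

For a piece $\tilde y$, choose a frame $(z^j)$ on the other side of $3K_1$, with the parity required for coupling. Take the frame of eigenfunctions for a truncated piece and the flat frame for a remainder. Define $v^{z^j}$ by $\sum_j\langle h^i,z^j\rangle v^{z^j}=\tilde y^i$. Then $\sum_j(v^{z^j}\wedge z^j)h^i-\tilde y^i\in Z$, and the bounds follow from the definition of a hub. ∎

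For flat $z$, the operator $v\wedge z$ is the sum over $k$ of the stars

$$(v_k\varphi_k)\wedge z=(-\bar v_kz)\wedge\varphi_k.\tag{3.8}$$

**Proposition 3.8.** *Let $\psi_0$ be a fixed $N$-frame with finitely many modes, and let $g$ be an $N$-frame with modes in $[K^{1-\delta_0},L]$. There is a tame control on $[0,T]$ such that $\|U_T\psi_0-g\|\le2K^{-c_0}$.*

*Proof.* Take $\delta=\delta_0$, $\theta=\theta_0$, $P=P_{\le K^{1-\delta}}$ and a hub $h\in Z^N$.

*First step: reaching $h+o(1)$.* Apply a kick of strength $K^{1-\delta/2}$ and duration $K^{-2}$. Use (3.1), and (3.3) with $\Phi$ compactly supported in $(0,\infty)$. By $\mathrm{(C_1)}$, the new state is within $o(1)$ of a frame with modes in $[K^{1-\delta},K]$. Proposition 3.6 then leads to a localized frame $\psi_1=h+o(1)$.

This error has no known rate. We now cancel its low-frequency part exactly.

*Second step: a continuous family of controls.* Let $S_0$ be given by Lemma 3.3, and set $S=S_0e^{-iTA}$. On the range of $P$, define

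$$\Lambda=(I-P)S^{-1}(I-PSPS^{-1}P)^{-1}.$$

Then $PS\Lambda=I$ and $\|\Lambda\|\le C_*$. Let $\rho\in(0,1)$, and let $\mathcal B$ be the closed ball of radius $\rho/C_*$ in $(\operatorname{Ran}P)^N$. For $\xi\in\mathcal B$, put $y=P_{\le K}\Lambda\xi$, and let $X=\sum v^z\wedge z$ be given by Lemma 3.7. By (3.4), $y=\Lambda\xi+o(1)$, and $PS$ is $o(1)$ on $Z$. Therefore

$$PS(h+Xh)=\xi+o(1).\tag{3.9}$$

Divide $[0,T]$ into $8N$ equal intervals, one for each $z$. If $z$ is an eigenfunction, apply Lemma 3.5 to the single star $v^z\wedge z$. If $z$ is flat, apply it with exponent $1/3$ to the nonzero stars (3.8) with $v=v^z$. Start the $k$-th star at the relative time

$$t_k=T'\sum_{p<k}\min\big(1,K^{2\theta}\rho^{-2}\max_j|y_p^j|^2\big).$$

The summand equals one whenever the $p$-th star is nonzero, and the full sum is at most $K^{2\theta}$. So the required subintervals fit and do not overlap. For fixed $K$, the resulting propagator $U_\xi$ and phase $\beta(\xi)$ are continuous in $\xi$.

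The product of the exponentials of the stars (3.8) is $I+v\wedge z+O(\|v\|^2)$. To see this, apply it to a unit vector $f$, and let $b_k$ be the component along $z$ before the $k$-th rotation. That rotation adds $v_kb_k+O(|v_k|^2)$ to $f_k$, and $-\bar v_kf_k+O(|v_k|^2)$ to $b_k$. The Cauchy–Schwarz inequality gives $b_k=\langle f,z\rangle+O(\|v\|)$, and the formula follows.

*Third step: a fixed point.* By (3.7) and (3.9), uniformly on $\mathcal B$,

$$\Gamma(\xi):=e^{i\beta(\xi)}PS_0U_\xi\psi_1=\xi+O(\rho^2)+o(1).$$

Fix $\rho$ small. For large $K$, the continuous map $\xi\mapsto\xi-\Gamma(\xi)$ sends $\mathcal B$ into itself. Brouwer's theorem gives a zero of $\Gamma$.

The corresponding frame $S_0U_\xi\psi_1$ is localized and is annihilated by $P$. It is thus within $O(K^{-\infty})$ of a frame with modes in $[K^{1-\delta_0},L]$, for some $L$. Proposition 3.6 completes the proof. ∎

### 3.6 Proof of Theorem 3.1

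An error $K^{-c_0}$ in $L^2$ need not be small in $H^3$. The next proposition reduces it by a fixed power of $K$, and can be repeated.

**Proposition 3.9.** *Let $\theta=c_0/10$. There are an $N$-frame $h$ with modes in $[K^{1-\delta_0},K]$ and a tame control on $[0,T]$, with propagator $R$, such that $Rh=h+O(K^{-c_0})$ and the following holds. For all localized frames $\psi,\phi$ within $O(K^{-c_0})$ of $h$, some tame control on $[0,T]$ satisfies*

$$\|U_T\psi-R\phi\|\le K^{-\theta/2}\|\psi-\phi\|+O(K^{-\infty}).$$

*Proof.* Take $\delta=\theta/(4\kappa)$, and define $P$ and $Z$ with this $\delta$. Set $d=16N$, $m=d^2$ and $\tau=T/(2m+2)$. Let $S=S_0e^{-i\tau A}$, where $S_0$ is given by Lemma 3.3 in time $\tau$.

*First step: the reference control.* Let $J=[K^{1-\delta/3},K^{1-\delta/5}]$. Choose a $d$-dimensional space $F\subset\operatorname{Ran}P_J$ containing $Z$ and $P_JS^{-1}Z$. By (3.4), up to errors $O(K^{-\infty})$ on unit vectors, $S^{-1}Z\subset F$ and the modes of $SF$ lie in $[K^{1-\delta_0},K]$.

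Choose an $N$-frame $h$ in $F$ at random, with the unitarily invariant law. For a fixed $N$-frame $z$ in $F$, the law of $\det(\langle h^i,z^j\rangle)$ depends only on $N$ and has no atom at zero. A union bound over sixteen frames therefore gives $h$ such that both $h$ and $Sh$ are hubs.

The Lie algebra $\mathfrak{su}(F)$ has a basis $f^i\wedge g^i$, $2\le i\le m$, where each pair $(f^i,g^i)$ is orthonormal. Indeed, in an orthonormal basis $(e_a)$ it is spanned by the operators

$$e_a\wedge e_b,\qquad (ie_a)\wedge e_b,\qquad \frac{i(e_a-e_b)}{\sqrt2}\wedge\frac{e_a+e_b}{\sqrt2}\qquad(a<b).$$

Fix a star $e\wedge\varphi_l$ with $e,\varphi_l\in\mathcal Z$ and $e$ flat. For $2\le i\le m$, choose a unitary map $O_i$ of $F$ sending $(f^i,g^i)$ to $(e,\varphi_l)$. Put $O_{m+1}=I$. Define

$$R_0=I,\qquad R_1=S,\qquad R_{i+1}=G_ie^{-i\tau A}R_i\quad(1\le i\le m),\qquad R=R_{m+1}.$$

Here the propagators $G_i$, of duration $\tau$, are chosen successively by Proposition 3.6 so that $R_{i+1}|_F=O_{i+1}+O(K^{-c_0})$. Then $Rh=h+O(K^{-c_0})$, and

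$$R_i^{-1}(e\wedge\varphi_l)R_i=f^i\wedge g^i+O(K^{-c_0})\qquad(2\le i\le m).\tag{3.10}$$

After each $R_i$, $0\le i\le m$, the reference control vanishes for a time $\tau$. We shall insert there a pulse generated by some $X_i$.

*Second step: choice of the $X_i$.* Put $r=\phi-\psi$ and

$$y_{(1)}=(I-P)S(I-PS^{-1}PSP)^{-1}Pr,\qquad y_{(0)}=r-S^{-1}y_{(1)}.$$

Both tuples are localized, have norm $O(\|r\|)$ and are annihilated by $P$. Truncate them at a suitable $L$. Apply Lemma 3.7, with $\rho=C\|r\|$, to $(h,y_{(0)})$ and $(Sh,y_{(1)})$. This gives $X_0$ and $X_1$, of norm $O(\|r\|)$, such that

$$r-(X_0+S^{-1}X_1S)h=r'+O(K^{-\infty}),\qquad r'\in F^N,\qquad\|r'\|\le C\|r\|.$$

For a tuple $v$, consider the matrix $\langle v^i,h^j\rangle+\langle h^i,v^j\rangle$. It vanishes if $v=Yh$ with $Y$ skew-adjoint. For $v=r$ it is $O(K^{-c_0}\|r\|)$, because orthonormality gives $\langle r^i,\phi^j\rangle+\langle\psi^i,r^j\rangle=0$. So $r'$ is tangent at $h$ to the manifold of $N$-frames of $F$, up to $O(K^{-c_0}\|r\|)+O(K^{-\infty})$.

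Since $d>N$, this tangent space is $\mathfrak{su}(F)h$. By unitary invariance, the map $Y\mapsto Yh$ has a right inverse with norm depending only on $N$. In view of (3.10), we can choose $X_i=x_i\,e\wedge\varphi_l$ for $i\ge2$, with real $x_i=O(\|r\|)$, such that

$$\sum_{i=0}^mR_i^{-1}X_iR_ih=r+O(K^{-c_0}\|r\|)+O(K^{-\infty}).\tag{3.11}$$

*Third step: insertion of the pulses.* By Lemma 3.7 and (3.8), each $X_i$ satisfies the assumptions of Proposition 3.4 with $\eta=CK^\theta\|r\|$ and $\eta'=CK^{-\theta}\|r\|$. All intermediate states are localized. By (ii), the $i$-th pulse acts on them as $e^{-i\tau A}(I+X_i)$, up to $O(K^{-\infty})$ and an error

$$CK^{\kappa\delta}(K^{-\theta}\|r\|+K^{2\theta}\|r\|^2)\le CK^{-3\theta/4}\|r\|.$$

Multiplying the finitely many factors, we obtain

$$R^{-1}U_T\psi=\psi+\sum_{i=0}^mR_i^{-1}X_iR_i\psi+O(K^{-3\theta/4}\|r\|)+O(K^{-\infty}).$$

The result follows from (3.11) and $\psi=h+O(K^{-c_0})$. ∎

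*Proof of Theorem 3.1.* Let $n=\lceil120/\theta\rceil$, and divide $[0,T]$ into $n+2$ equal intervals. Let $h$ and $R$ be given by Proposition 3.9 for this duration.

On the first interval, Proposition 3.8 steers $\psi_0$ to a localized frame $h+O(K^{-c_0})$. The same proposition for $\bar\psi_f$ and $\bar h$, followed by time reversal, gives a tame control on the last interval whose propagator $U_f$ satisfies $U_f^{-1}\psi_f=h+O(K^{-c_0})$.

The frames $R^{j-n}U_f^{-1}\psi_f$, $0\le j\le n$, are localized and within $O(K^{-c_0})$ of $h$. Apply Proposition 3.9 on the $n$ middle intervals, with these frames successively in the role of $\phi$. We obtain a tame control $u$ on $[0,T]$ such that

$$\|\psi(T)-\psi_f\|\le K^{-60}.$$

The first two time derivatives of $\psi$ solve the Schrödinger equation in (1.1) with the source terms $-\dot u\mu\psi$ and $-2\dot u\mu\partial_t\psi-\ddot u\mu\psi$. Since $\|u\|_{C^2}\le K^9$, unitarity gives $\|\partial_t\psi\|\le CK^9$ and $\|\partial_t^2\psi\|\le CK^{18}$. As $u$ vanishes near $T$, we have $\|A^2\psi(T)\|\le CK^{18}$. By interpolation,

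$$\|A^{3/2}(\psi(T)-\psi_f)\|\le CK^{-60/4}K^{54/4}\longrightarrow0.\qquad∎$$

### 3.7 Proof of Proposition 3.4

We write $x\preceq y$ if $x\le K^{C\delta}y$ for large $K$, with an absolute constant $C$. This absorbs constants, logarithms and factors $K^{o(1)}$. The constant $\kappa$ is chosen at the end, large compared with these finitely many $C$. Set

$$\gamma=K^\delta/\tau,\qquad\varrho=\eta\tau^{-1/2}.$$

*First step: the control.* Let $\chi$ be a real even Schwartz function with $\hat\chi(0)=1$ and $\operatorname{supp}\hat\chi\subset[-1,1]$. Put $\chi_\gamma(t)=\gamma\chi(\gamma(t-\tau/2))$. To a star $y\wedge\varphi_l$ we associate

$$a(t)=2\chi_\gamma(t)\operatorname{Re}\sum_k\alpha_ke^{-i(\lambda_k-\lambda_l)t},\qquad\alpha_k=\frac{iy_k}{D_{kl}}.\tag{3.12}$$

For a sum of stars we add these functions.

By Lemma 2.2(i), $|D_{kl}|\ge cK^{1-\delta}/L$ for coupled indices, so $|\alpha_k|\preceq|y_k|$. The eigenvalue gaps at indices at least $K^{1-\delta}$ are much larger than $\gamma$. The terms of the sum in (3.12) therefore have disjoint spectra after multiplication by $\chi_\gamma$. Hence

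$$\|a\|_{L^2}\preceq\varrho,\qquad\|a\|_{L^\infty}\le K^2,\qquad\operatorname{supp}\hat a\subset\{K^{2-2\delta}\le|\omega|\le CL^2\}.\tag{3.13}$$

Since $\gamma\tau=K^\delta$, the functions $a$ and $\dot a$ are $O(K^{-\infty})$ outside $[\tau/4,3\tau/4]$, in $L^1\cap L^\infty$.

The pulse is $u(t)=\zeta(t/\tau)\dot a(t)$, where $\zeta\in C_0^\infty(0,1)$ is symmetric about $1/2$ and equals one on $[1/4,3/4]$. Bernstein's inequality gives $\|u\|_{C^2}\le K^9$. Time reversal replaces $a(t)$ by $-a(\tau-t)$, which only changes the arguments of the $\alpha_k$.

*Second step: bilinear estimates.* Let $\Omega=K^{2+\delta}$. Define $w_p(\omega)=(\gamma+|\omega-\lambda_p|)^{-1}$ for $|\omega|\le\Omega$, and $w_p=0$ elsewhere. Let $\mathcal X$ be the space of functions $\phi(t)=\sum\phi_p(t)\varphi_p$ with time spectrum in $[-\Omega,\Omega]$, normed by

$$\|\phi\|_{\mathcal X}^2=\sum_pN_p(\phi)^2,\qquad N_p(\phi)=\|w_p^{-1/2}\hat\phi_p\|_{L^2(-\Omega,\Omega)}.$$

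For $p>K^{1+\delta}$ we have $w_p\le Cp^{-2}$. For all $p$, $\int w_p\le C\log K$. Thus

$$\|\hat\phi_p\|_{L^1}\preceq\min(1,K/p)N_p(\phi),\qquad\sup_t\big(\|\phi(t)\|+K^{-1}\|A^{1/2}\phi(t)\|\big)\preceq\|\phi\|_{\mathcal X}.\tag{3.14}$$

Set $J=K^{5\delta}\tau^{-1/8}$. Split the matrix $D$ into a near part $D^{\rm n}$, consisting of the entries with $J|p-q|<\min(p,q)$, and a far part $D^{\rm f}$. We claim that, for unit vectors $\phi,\phi'\in\mathcal X$,

$$\Big|\int a^2\langle Q\phi,\phi'\rangle\Big|\preceq\varrho^2,\qquad\Big|\int a\langle D^{\rm n}\phi,\phi'\rangle\Big|\preceq\varrho,\qquad\Big|\int a\langle D^{\rm f}\phi,\phi'\rangle\Big|\preceq\tau^{1/8}\varrho .\tag{3.15}$$

The first estimate follows from (3.13) and (3.14).

For the near part, the contribution of $(p,q)$ is at most

$$|D_{pq}|\iint|\hat a(\omega'-\omega)|\,|\hat\phi_q(\omega)|\,|\hat\phi'_p(\omega')|\,d\omega\,d\omega'.$$

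On the support of the integrand, either $w_p(\omega')^{1/2}\preceq1/\max(K,p)$ or $w_q(\omega)^{1/2}\preceq1/\max(K,q)$. This is clear if $p$ or $q$ exceeds $K^{1+\delta}$. Otherwise $|\lambda_p-\lambda_q|\le CK^{2-3\delta}$, and (3.13) forces $|\omega'-\lambda_p|$ or $|\omega-\lambda_q|$ to exceed $K^{2-2\delta}/3$.

Apply Young's inequality, with $\hat a$ and the factor carrying the small weight in $L^2$, and the other factor in $L^1$. By (3.14) and Lemma 2.2(i), the contribution of $(p,q)$ is

$$\preceq\varrho\,\frac{\min(1,K/\max(p,q))}{|p-q|}\,N_q(\phi)N_p(\phi').$$

The diagonal of $D$ vanishes, and the displayed fraction has row and column sums $O(\log K)$. Schur's test gives the second estimate.

For the far part, we use $|D^{\rm f}_{pq}|\le CJ$. By additivity and conjugation, it suffices to treat $\chi_\gamma\sum_k\alpha_ke^{-i(\lambda_k-\lambda_l)t}$ for one star. Write $|\hat\phi_q|=w_q^{1/2}f_q$ and $|\hat\phi'_p|=w_p^{1/2}g_p$. Since $\|\hat\chi_\gamma\|_{L^1}\le C\gamma$, the integral is at most $CJ\gamma\sup_xI(x)$, where

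$$I(x)=\int\sum_{k,p,q}|\alpha_k|\,(w_p^{1/2}g_p)(\omega+\lambda_k+x)\,(w_q^{1/2}f_q)(\omega)\,d\omega .$$

An interval of length $R\ge1$ contains $O(\sqrt R)$ eigenvalues, so $\sum_qw_q\le C\gamma^{-1/2}$. Since also $w_k\le\gamma^{-1}$, the terms $p=k$ contribute at most $C\gamma^{-3/4}\|\alpha\|_{\ell^2}$.

By the Cauchy–Schwarz inequality, the terms $p\ne k$ contribute at most

$$\|\alpha\|_{\ell^\infty}\Big(\sup_z\sum_{k\le L,\ p\ne k}w_p(z+\lambda_k)\Big)^{1/2}\Big(\sup_z\sum_{k\le L,\ q}w_q(z-\lambda_k)\Big)^{1/2}.$$

Both suprema are $\preceq1$. For $p,q\le K^{1+\delta}$, this follows from (2.3) by summing over unit intervals. The larger indices contribute $O(L/K^{1+\delta})$. Adding the stars, the far part is $\preceq J(\gamma^{1/4}\eta+\gamma\eta')\preceq\tau^{1/8}\varrho$. This proves (3.15).

*Third step: expansion of the propagator.* Let $\mathcal V=aD+a^2Q$ and

$$\mathcal Gh(t)=-i\int_0^\tau e^{-isA}h(t-s)\,ds .$$

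On the $p$-th mode, $\mathcal G$ is a Fourier multiplier bounded by $\min(\tau,2/|\omega-\lambda_p|)$. On $[-\Omega,\Omega]$ this bound is $\preceq w_p$.

Let $f=P_{\le L}f$ be a unit vector. Let $\chi_0$ be the convolution of $\mathbf 1_{[-\tau,2\tau]}$ with $\gamma\chi(\gamma\,\cdot)$, so that $\chi_0=1+O(K^{-\infty})$ in $C^1([0,\tau])$. Define

$$\phi^{(0)}=\chi_0e^{-itA}f,\qquad\phi^{(j+1)}=\mathcal G(\mathcal V\phi^{(j)}).$$

The time spectrum of $\phi^{(j)}$ lies in $\{|\omega|\le C(j+1)L^2\}$, hence in $[-\Omega,\Omega]$ for fixed $j$ and large $K$. By (3.15) and duality,

$$\|\phi^{(0)}\|_{\mathcal X}\preceq1,\qquad\|\phi^{(j+1)}\|_{\mathcal X}\preceq\varrho\|\phi^{(j)}\|_{\mathcal X}.\tag{3.16}$$

For $\kappa$ large, each iteration thus gains at least a factor $K^{-\delta}$.

We have $(i\partial_t-A)\mathcal Gh(t)=h(t)-e^{-i\tau A}h(t-\tau)$. By (3.14) and the decay of $a$, the functions $\mathcal V\phi^{(j)}$ are $O(K^{-\infty})$ outside $[0,\tau]$. Consequently, on $[0,\tau]$ the sum $\sum_{j\le n}\phi^{(j)}$ solves (2.1) with residual $-\mathcal V\phi^{(n)}+O(K^{-\infty})$ and initial value $f+O(K^{-\infty})$. Multiply it by $e^{ia\mu}$ and use unitarity. We obtain, for every fixed $n$,

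$$Uf=\sum_{j=0}^n\phi^{(j)}(\tau)+O(K^{C-n\delta}).\tag{3.17}$$

Moreover,

$$e^{i\tau A}\phi^{(j+1)}(\tau)=-i\int_{\mathbb R}e^{itA}\mathcal V\phi^{(j)}\,dt+O(K^{-\infty}).$$

The $p$-th coefficient of this integral vanishes unless $\lambda_p\le C(j+2)L^2$. With (3.17), this proves (i). Tameness follows from (i), applied to the pulse and to its time reversal.

We now keep the terms $j\le2$ in (3.17). By (3.14)–(3.16),

$$e^{i\tau A}Uf=(I+M^D+M^Q+M^{\rm n})f+r,\qquad\|r\|\preceq\tau^{1/8}\varrho^2+\varrho^3+O(K^{-\infty}).\tag{3.18}$$

Here

$$M^D_{pq}=-iD_{pq}\,\hat a(\lambda_p-\lambda_q),\qquad M^Q_{pq}=-iQ_{pq}\,\widehat{a^2}(\lambda_p-\lambda_q),$$

$$M^{\rm n}_{q'q}=-\sum_pD^{\rm n}_{q'p}D^{\rm n}_{pq}\,H(\lambda_{q'}-\lambda_p,\lambda_p-\lambda_q),\qquad H(x,y)=\iint_{s<t}a(t)a(s)e^{ixt+iys}\,ds\,dt.$$

Only indices at most $CL$ occur when these matrices act on $f$. We restrict them to such indices.

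*Fourth step: the matrix $M^D$.* For one star, $M^D=M-M^*$, where

$$M_{pq}=-iD_{pq}\sum_k\alpha_k\hat\chi_\gamma(\lambda_p-\lambda_q-\lambda_k+\lambda_l).$$

The terms with $(p,q)=(k,l)$ produce exactly $y\wedge\varphi_l$.

Every other nonzero term has size $\preceq|y|_\infty$, because $|\lambda_p-\lambda_q|\ge K^{2-2\delta}$ implies $|D_{pq}|\preceq1$. It also has $p\ne k$, since $p=k$ would force $q=l$. By (2.3), each row and each column contains $\preceq\gamma$ such terms. Schur's test and summation over the stars give

$$\|M^D-X\|\preceq\gamma\eta'.\tag{3.19}$$

*Fifth step: the matrix $M^{\rm n}$.* The arguments of $H$ satisfy $|x|,|y|\le CL^2/J$, which is much smaller than $K^{2-2\delta}$. Use Fourier inversion, and then symmetrize under $\omega\mapsto x+y-\omega$:

$$H(x,y)=\frac1{2\pi i}\int\frac{\hat a(\omega)\hat a(x+y-\omega)}{y-\omega}\,d\omega=\frac{y-x}{4\pi i}\int\frac{\hat a(\omega)\hat a(x+y-\omega)}{(y-\omega)(\omega-x)}\,d\omega .$$

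Hence $|H|\preceq\varrho^2/(JK^2)$. The row and column sums of $(|D_{pq}|)_{p,q\le CL}$ are $\preceq K$. Therefore

$$\|M^{\rm n}\|\preceq\varrho^2/J\le\tau^{1/8}\varrho^2.\tag{3.20}$$

Since $\|M^Q\|\le C\|a\|_{L^2}^2\preceq\varrho^2$, assertion (ii) follows from (3.18)–(3.20).

*Sixth step: the matrix $M^Q$.* For one star, write $a^2=2\|\alpha\|_{\ell^2}^2\chi_\gamma^2+b$. The function $b$ is $\chi_\gamma^2$ times a sum of exponentials, with frequencies $\lambda_k-\lambda_{k'}$ ($k\neq k'$) and $\pm(\lambda_k+\lambda_{k'}-2\lambda_l)$.

The Fourier transform of $\chi_\gamma^2$ is $O(\gamma)$ and is supported in $[-2\gamma,2\gamma]$. So (2.3) gives $|\hat b|\preceq(\gamma\eta')^2\preceq\gamma\eta'$. By Lemma 2.2(ii) and Schur's test, the contribution of $b$ to $M^Q$ has norm $\preceq\gamma\eta'$.

On modes at least $K^{1-\delta}$, the remaining contribution is diagonal, because the gaps exceed $2\gamma$. It equals $-i\beta I$ up to an error $\preceq\varrho^2/K$, where

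$$\beta=2\|\alpha\|_{\ell^2}^2\,\|\chi_\gamma\|_{L^2}^2\int_0^1Q\ \preceq\ \varrho^2 .$$

Together with (3.18)–(3.20), this proves (iii). ∎

## 4 Local exact controllability

Let $\mathcal M$ be the Hilbert manifold of $N$-frames in $(H^3_{(0)})^N$. Frames with finitely many modes are dense in $\mathcal M$, by truncation and orthonormalization. Every tangent vector at $\psi\in\mathcal M$ has the form $Y\psi$, with $Y$ skew-adjoint of finite rank.

Theorem 3.1 holds for frames of every size. By unitarity, it has the following consequence.

**(D)** *For every $\tau>0$, the propagators in time $\tau$ are dense in the unitary group of $L^2$ for the strong topology.*

**Theorem 4.1.** *For every $\psi_0\in\mathcal M$ and $T>0$, the set of states reachable from $\psi_0$ at time $T$ has nonempty interior in $\mathcal M$.*

*Proof.* Let $\tau=T/4$. The free evolution is a homeomorphism of $\mathcal M$, so it suffices to reach an open set at some time not exceeding $T$.

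By Lemma 2.2(iii), there are disjoint sets $\Sigma^+,\Sigma^-$ of $N$ indices such that $b_q^\pm\ne0$ for $q\in\Sigma^\pm$. Consider the condition

$$\det(\psi_q^j)_{j\le N,\,q\in\Sigma^\pm}\ne0\quad\text{for both signs}.\tag{4.1}$$

It defines a nonempty $L^2$-open set of frames, invariant under the free evolution. By (D), we reach in time $\tau$ a frame $\psi\in\mathcal M$ satisfying (4.1).

*First step: reaching a frame with finitely many modes.* Up to an isomorphism that is diagonal in $k$, the differential of $u\mapsto U_\tau\psi$ at $u=0$ is

$$\mathcal L_\psi v=\Big(k^3\sum_q\mu_{kq}\psi_q^j\,\hat v(\lambda_k-\lambda_q)\Big)_{j,k}\in(\ell^2)^N .$$

By Proposition 2.1, $\|\mathcal L_\psi\|\le C\|\psi\|_{H^3}$.

The series $F_j^\pm(t)=\sum_qb_q^\pm\psi_q^je^{-i\lambda_qt}$ converge uniformly. For each sign, they are linearly independent on $(0,\tau)$, by (4.1) and Beurling's theorem. Choose $g_j^\pm\in C_0^\infty(0,\tau)$ with $\int g_j^\pm F_i^\pm=\delta_{ij}$. Define a bounded real-linear map from $(\ell^2)^N$ to $L^2((0,\tau),\mathbb R)$ by

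$$\mathcal Ed=2\operatorname{Re}\sum_{j,k}d_k^j\,g_j^{\pm}(t)\,e^{-i\lambda_kt},$$

where the sign is that of $(-1)^k$.

We claim that $\mathcal L_\psi\mathcal E-I$ is compact. Keep $\mathcal E$ fixed, and replace $\psi$ by $P_{\le n}\psi$ in $\mathcal L_\psi$. The entries of the product involve

$$\widehat{g_j^\pm}(\lambda_k-\lambda_q-\lambda_{k'})\quad\text{and}\quad\widehat{\overline{g_j^\pm}}(\lambda_k-\lambda_q+\lambda_{k'}),\qquad q\le n.$$

Except for the first one when $k=k'$, these decay rapidly in $k+k'$ and give a Hilbert–Schmidt operator. The remaining diagonal blocks converge, along each parity, to

$$\Big(\sum_{q\le n}b_q^\pm\psi_q^i\,\widehat{g_j^\pm}(-\lambda_q)\Big)_{i,j}.$$

As $n\to\infty$, these matrices tend to the identity, and $\mathcal L_{P_{\le n}\psi}\to\mathcal L_\psi$ in norm. The claim follows.

Thus $\mathcal L_\psi$ has closed range of finite codimension, and $P_{>M}\mathcal L_\psi$ is onto for large $M$. By the surjective mapping theorem, small controls allow $P_{>M}U_\tau\psi$ to take every value near $P_{>M}e^{-i\tau A}\psi$. We choose a value with finitely many modes. We have then reached a frame with finitely many modes that still satisfies (4.1). Call it $\psi$ again.

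*Second step: the missing directions have finitely many modes.* For a control $u$ on $[0,T']$, set

$$\mathcal R(u)=\Big\{i\int_0^{T'}v(t)\,U_t^{-1}\mu U_t\psi\,dt\ ;\ v\in L^2((0,T'),\mathbb R)\Big\}\subset T_\psi\mathcal M .$$

Let $\mathcal R_0$ correspond to the zero control on $[0,\tau]$. By the first step, $\mathcal R_0$ is closed and has finite codimension.

Suppose that a functional $\operatorname{Re}\sum_j\langle\cdot,\xi^j\rangle$, with $(k^{-3}\xi_k^j)\in\ell^2$, annihilates $\mathcal R_0$. Then

$$\operatorname{Im}\sum_{k,q}\mu_{kq}\Big(\sum_j\psi_q^j\bar\xi_k^j\Big)e^{i(\lambda_k-\lambda_q)t}=0\quad\text{in }L^2(0,\tau).$$

Here $q$ ranges over a finite set, and the coefficients are square summable. The set of frequencies $\pm(\lambda_k-\lambda_q)$ is uniformly separated and has upper density zero. For large $k$, each frequency occurs only once.

Beurling's theorem therefore gives $\mu_{kq}\sum_j\psi_q^j\bar\xi_k^j=0$ for large $k$ and all $q$. By (4.1), $\xi$ has finitely many modes.

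*Third step: no direction is missing.* Consider all controls defined on intervals $[0,T']$, with $\tau\le T'<2\tau$, that vanish on $[0,\tau]$. Their spaces $\mathcal R(u)$ contain $\mathcal R_0$, so they are closed and have finite codimension. Choose $u$ with minimal codimension. Extending a control can only enlarge this space, so it leaves $\mathcal R(u)$ unchanged.

Let $\xi$ annihilate $\mathcal R(u)$. By the second step, $\xi\in(L^2)^N$. Along every extension of $u$ we have $\operatorname{Im}\sum_j\langle\mu U_t\psi^j,U_t\xi^j\rangle=0$. By (D), this remains true with any unitary operator $\mathcal U$ in place of $U_t$. In terms of $\Xi=\sum_j\psi^j\wedge\xi^j$, it reads

$$\operatorname{tr}(\mu\,\mathcal U\,\Xi\,\mathcal U^{-1})=0 .$$

Suppose that $\Xi$ has nonzero eigenvalues $is_1,\dots,is_r$. Then $\sum_ns_n\langle\mu f^n,f^n\rangle=0$ for every $r$-frame $f$. Concentrating the $f^n$ near arbitrary points gives $\sum_ns_n\mu(x_n)=0$ for all $x_1,\dots,x_r$. This is impossible, because $\mu$ is not constant. Hence $\Xi=0$.

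For every skew-adjoint $Y$ of finite rank, we now have $2\operatorname{Re}\sum_j\langle Y\psi^j,\xi^j\rangle=\operatorname{tr}(Y\Xi)=0$. So $\xi$ annihilates $T_\psi\mathcal M$, and therefore $\mathcal R(u)=T_\psi\mathcal M$. The end-point map is a submersion at $u$, and its image contains an open set. ∎

## 5 Global exact controllability

*Proof of the Main Theorem.* **(a) implies (b).** Choose an orthonormal basis of the span of the $\psi_0^j$, and take its image under the unitary operator relating $\psi_0$ to $\psi_f$. Both frames lie in $H^3_{(0)}$. By linearity of (1.1) in the state, it suffices to steer one to the other. We may thus assume that $\psi_0,\psi_f\in\mathcal M$.

By Theorem 4.1, every point of some nonempty open set $\mathcal O_0\subset\mathcal M$ is reachable from $\psi_0$ in time $T/3$. Apply the same theorem to $\bar\psi_f$ and reverse time. This gives a nonempty open set $\mathcal O_f$ whose points can all be steered to $\psi_f$ in time $T/3$.

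Each of these sets contains a frame with finitely many modes. By Theorem 3.1, some control steers a point of $\mathcal O_0$ into $\mathcal O_f$ in time $T/3$. Concatenating the three controls proves (b).

**(b) implies (c)** is immediate.

**(c) implies (a).** Suppose that $\mu'(0)=\mu'(1)=0$. Then multiplication by $\mu$ is bounded on $H^3_{(0)}$. For a bounded control operator, the set reachable from a given state with $L^2$ controls lies in a countable union of compact sets [1, Theorem 3.6]. By Baire's theorem, it cannot contain $\mathcal S\cap H^3_{(0)}$. Thus $\mathrm{(C_2)}$ is necessary.

Suppose next that $\check\mu=\mu$. Then $\psi-\check\psi$ solves the Schrödinger equation with source term $(V-\check V)\check\psi$. For every control,

$$\|\psi(T)-\check\psi(T)\|\le\|\psi_0-\check\psi_0\|+T\|V-\check V\|_{L^\infty}.$$

So $\sqrt2\sin\pi x$ cannot be steered to $\sqrt2\sin2\pi x$ when $T\|V-\check V\|_{L^\infty}<2$. Thus $\mathrm{(C_3)}$ is necessary. ∎

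**Remark 5.1.** Condition $\mathrm{(C_1)}$ cannot simply be dropped. Suppose that $\mu$ is constant on an open interval, and let $\phi\in C_0^\infty$ be supported there. Then $t\mapsto|\langle\psi(t),\phi\rangle|$ is Lipschitz with constant $\|A\phi\|$, whatever the control. Even $L^2$-approximate controllability then fails in small time.

## 6 Appendix

### 6.1 Proof of Lemma 2.2

Put $r=\varphi_p\varphi_q$, $s=\varphi_p'\varphi_q'$, $w=\varphi_p'\varphi_q-\varphi_p\varphi_q'$ and $\omega=\lambda_p-\lambda_q$. The eigenvalue equations give

$$w'=-\omega r,\qquad r''=2s+(2V-\lambda_p-\lambda_q)r,\qquad 2s'=(2V-\lambda_p-\lambda_q)r'+\omega w .$$

Hence $\omega w=(4s-r'')'+2V'r$. At the endpoints, $r=r'=w=0$ and $r''=2s$. Integrating by parts, we obtain $\omega\mu_{pq}=\int_0^1\mu'w$, and then

$$\omega^2\mu_{pq}=2\big[\mu's\big]_0^1-4\int_0^1\mu''s-\int_0^1\mu'''r'+2\int_0^1\mu'V'r.\tag{6.1}$$

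By (2.2) and $\mu''\in H^1$, the three integrals are $O(pq/|p-q|+p+q)$. Evaluating the boundary term with (2.2) proves (i).

Similarly, $\omega Q_{pq}=\int_0^1Q'w=O(p+q)$. The formula for $Q_{pp}$ follows directly from (2.2). This proves (ii).

For fixed $q$ and $p=k\to\infty$, the integrals in (6.1) are $o(k)$, by the Riemann–Lebesgue lemma. Therefore

$$b_q^\pm=\frac{2\sqrt2}{\pi^3}\big(\pm\mu'(1)\varphi_q'(1)-\mu'(0)\varphi_q'(0)\big)=\frac{4q}{\pi^2}\big(\pm(-1)^q\mu'(1)-\mu'(0)\big)+O(1).$$

Under $\mathrm{(C_2)}$, for each sign, this is nonzero for all large $q$ of at least one parity. ∎

### 6.2 Proof of Lemma 3.2

Take $u=\dot a$ with $a(t)=s\vartheta(t/\sigma)$, where $\vartheta$ is smooth, equals $0$ near $0$ and equals $1$ near $1$. Then $\|u\|_{C^2}\le CK^7$. The time-reversed control has the same form, so it suffices to treat $W$.

Let $\phi$ solve (2.1) with $\phi(0)=f$. Comparing it with the constant function $f$ gives

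$$\|\phi(\sigma)-f\|\le\int_0^\sigma\|(A+aD+a^2Q)f\|\,dt\le C\sigma(\|Af\|+s^2\|f\|).$$

This is (3.1).

For (3.2), take $f$ with finitely many modes and rescale time to $[0,1]$. The equation becomes $i\partial_t\phi=(\sigma A+B(t))\phi$, with $B(t)$ symmetric. Since $s^2\sigma\le1$,

$$\|\partial_t^jB(t)g\|\le C_j\big(\|(\sigma A)^{1/2}g\|+\|g\|\big)\qquad(j\ge0).$$

Set $E_n=\sum_{j\le n}\|\partial_t^j\phi\|$. Differentiate the equation $j$ times. Interpolation and induction on $j$ give $\|\sigma A\partial_t^j\phi\|\le C_jE_{j+1}$. So $\partial_t^j\phi$ solves the same equation as $\phi$, with a source term of norm at most $C_jE_j$. Gronwall's lemma yields $E_n(1)\le C_nE_n(0)$.

Near both endpoints $a$ is constant, and there $\|\partial_t^j\phi\|=\|(\sigma A)^j\psi\|$. This proves (3.2).

Finally, (3.2) and $\sigma\ge K^{-2}$ give $\|P_{>K^{1+\epsilon}}W^{\pm1}P_{\le L}\|\le C_n(L/K^{1+\epsilon})^{2n}$ for every $n$. Hence the kick is tame. ∎

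## Conclusion and open problems

One scalar control steers any finite number of particles exactly, in any time, between unitarily equivalent states of $H^3_{(0)}$. When $\mu'\ne0$ almost everywhere, the only obstructions are the vanishing of $\mu'$ at both endpoints and the reflection symmetry of $\mu$. Spectral resonances and vanishing coupling coefficients do not prevent controllability.

Two questions remain. The first concerns dipole moments whose critical set has positive measure but empty interior. They are covered neither by the Main Theorem nor by Remark 5.1. The second concerns the cost. Our argument gives no explicit bound on the norm of the exact control, and its optimal growth as $T\to0$ is not determined here.
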